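# Toric degenerations: non-existence over ℂ and existence over the p-adic numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kaveh and Manon posed the problem of re-embedding a given projective variety so that its tropical variety has a cone with toric initial ideal. We show that the answer depends on the ground field. Over ℂ, a very general hypersurface of degree $d$ and dimension $n\ge2$ has a toric degeneration, for some polarization, if and only if $d\le 2n+1$. More precisely, the least number of components in a degeneration to a reduced union of toric varieties is $\max(1,d-2n)$. Over a $p$-adic field, every normal projective variety with a smooth rational point has an embedding with a toric initial ideal. We determine all complete discretely valued fields over which toric models always exist.

## 1. Introduction

Markwig and Ren [MR1, MR2] constructed Gröbner fans over $R[[t]]$ in order to compute tropical varieties over valued fields such as $\mathbb Q_p$. Among the most useful cones of such a fan are those with toric initial ideal. They yield toric degenerations, finite Khovanskii bases and Newton–Okounkov polytopes [And, KM]. A given embedding may have no such cone. This paper decides whether some other embedding must have one.

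### Conventions

Varieties are geometrically integral. A *toric variety* is a variety with a dense orbit under a torus action. It need not be normal.

Let $K$ be a complete discretely valued field with uniformizer $\pi$, $\operatorname{val}\pi=1$, and residue field $k$. A *model* of a projective $K$-variety $X$ is a flat projective scheme over the valuation ring of a finite extension $K'/K$, with generic fibre $X_{K'}$. It is *toric* if its geometric special fibre is a toric variety.

If $X$ is defined over an algebraically closed field $k$, a *degeneration* of $X$ is the special fibre of a model of $X_{k((t))}$. No polarization and no $\mathbb G_m$-action is prescribed, so this includes all Gröbner degenerations of all embeddings. Over ℂ it also includes the special fibre of any flat projective family over a smooth curve whose other fibres are isomorphic to $X$. Indeed, the relative Isom scheme has countably many components, so one of them dominates the curve.

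For $g=\sum c_\beta y^\beta\in K[y]$ and a real vector $w$, put
$$\operatorname{in}_w(g)=\sum \overline{c_\beta\pi^{-\operatorname{val}c_\beta}}\;y^\beta\in k[y],$$
summed over the $\beta$ that minimize $\operatorname{val}c_\beta+w\cdot\beta$. For the trivial valuation we use the usual initial form. The ideal $\operatorname{in}_w(J)$ is generated by the initial forms of the elements of $J$.

### Previous results

Kaveh and Manon [KM, Problem 1] ask, given a projective variety, for an embedding in a projective toric variety whose tropicalization has a prime cone of maximal dimension. Such an embedding gives a toric degeneration. The following was known in characteristic zero.

* Kaveh, Manon and Murata [KMM] proved that every $n$-dimensional projective variety degenerates to a variety with a faithful action of an $(n-1)$-dimensional torus.
* Anderson, Küronya and Lozovanu [AKL] gave a sufficient condition for a toric degeneration in terms of complete intersection flags.
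* Some curves have no equivariant toric degeneration *for a fixed polarization* [IW, KMM]. Every smooth curve has one for a suitable polarization.
* Ilten and Lautsch [IL] proved that a general hypersurface of degree $d$ in $\mathbb P^{n+1}$ has a toric initial ideal *after a linear change of coordinates* if and only if $d\le 2n+1$. They suspected that in large degree there is no finite Khovanskii basis at all.

To my knowledge, no projective variety was known to have no toric degeneration.

### New results

**Theorem A.** *Let $X\subset\mathbb P^{n+1}_{\mathbb C}$ be a very general hypersurface of degree $d$, with $n\ge2$.*

1. *$X$ has a toric degeneration if and only if $d\le 2n+1$.*
2. *Among reduced degenerations of $X$ whose irreducible components are all toric, the least number of components is $\max(1,d-2n)$.*
3. *If a generically reduced degeneration of $X$ has fewer than $d-2n$ components, then one of them has a dominant rational map to a positive-dimensional variety of general type.*

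The "if" direction of (1) is due to [IL]. The converse gives a negative answer to the problem of Kaveh and Manon, already for a very general sextic surface. For $d\ge2n+2$, no ample line bundle on $X$ has a finitely generated value semigroup for any homogeneous full-rank valuation, since that would give a toric degeneration [And]. This confirms the suspicion of [IL] for very general hypersurfaces. It also shows that the theorem of [KMM] is optimal in every dimension $n\ge 2$, even if the polarization may be changed. Corollary 4.3 extends the non-existence to sufficiently ample divisors in any smooth projective variety $W$ with $\dim W\ge3$ and $H^1(W,\mathcal O_W)=0$.

In the $p$-adic setting of Markwig and Ren the answer is the opposite.

**Theorem B.** *Let $X\subset \mathbb P^N_K$ be a projective variety with homogeneous coordinate ring $A$. Assume one of the following.*

* *(a) $K$ is complete and discretely valued with residue field algebraic over $\mathbb F_p$, and $X$ is geometrically normal and has a smooth $K$-point.*
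* *(b) $K=\overline{\mathbb F}_p$ with the trivial valuation.*

*Then for every sufficiently divisible $m$ there are a basis of $A_m$ and a weight vector $w$ such that, for the ideal $J$ of the resulting embedding of $X$, the initial ideal $\operatorname{in}_w(J)$ is toric. Moreover, $X$ has a toric model in case (a) and a toric degeneration in case (b).*

The hypothesis on the field is sharp.

**Theorem C.**

1. *Let $K$ be complete and discretely valued with residue field $k$. Every geometrically normal projective variety over a finite extension of $K$ has a toric model if and only if $k$ is algebraic over a finite field.*
2. *Let $k$ be algebraically closed. Every projective variety over $k$ has a toric degeneration if and only if $k\cong\overline{\mathbb F}_p$ for some $p$.*

The negative results come from an obstruction in the Chow group of zero-cycles: if $(X,L)$ has a toric degeneration, then a positive multiple of $c_1(L)^n$ is rationally equivalent to a multiple of a single point. For curves this is the condition found in [KMM].

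The counterexamples in Theorem C are singular surfaces. We do not obtain a smooth counterexample defined over $\overline{\mathbb Q}$, and we do not claim Theorem A for a Zariski open set of hypersurfaces.

## 2. The obstruction

Let $R$ be a complete discrete valuation ring with fraction field $K$ and algebraically closed residue field. Let $\mathcal X\subset\mathbb P^N_R$ and $\mathcal Y$ be flat projective $R$-schemes whose generic fibres $X$ and $Y$ are $n$-dimensional varieties. Write $X_0$ and $Y_0$ for the special fibres. Let $\mathcal M$ be a line bundle on $\mathcal Y$, and let $\mu:Y\to X$ be a birational morphism with $\mu^*\mathcal O(1)\cong\mathcal M|_Y$.

**Theorem 2.1.** *Suppose that $X_0$ is generically reduced, with irreducible components $Z_1,\dots,Z_r$. Then $\mu^{-1}$ induces rational maps $\varphi_i:Z_i\dashrightarrow Y_0$. If for each $i$ either $Z_i$ is rational or $\varphi_i$ is constant, then there are points $q_i\in Y_0$ with*
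$$c_1(\mathcal M)^n\cap[Y_0]=\sum_{i=1}^r\deg(Z_i)\,[q_i]\quad\text{in } \mathrm{CH}_0(Y_0).$$

*Proof.* The scheme $\mathcal X$ is integral. At the generic point of $Z_i$, its local ring has maximal ideal generated by a uniformizer of $R$, so it is a discrete valuation ring. By the valuative criterion, the rational map $\varphi:\mathcal X\dashrightarrow\mathcal Y$ given by $\mu^{-1}$ is defined at that point. This defines $\varphi_i$.

Let $X^\circ\subset X$ be a dense open set over which $\mu$ is an isomorphism. The closure of $X\setminus X^\circ$ meets $X_0$ in dimension less than $n$. Hence there is an open set $U\subset\mathcal X$, meeting every $Z_i$, such that:

* $U$ is smooth over $R$, $\varphi$ is defined on $U$, and $U_K\subset X^\circ$;
* $U\cap Z_i$ is isomorphic to an open subset of $\mathbb A^n$ whenever $Z_i$ is rational.

All closed points of $U\cap Z_i$ have rationally equivalent images in $Y_0$. This is clear if $\varphi_i$ is constant. Otherwise, join two such points by a line in $\mathbb A^n$; the restriction of $\varphi_i$ extends to a morphism $\mathbb P^1\to Y_0$. Let $q_i$ be any one of these images.

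A general linear space of codimension $n$ meets $X_0$ transversally and only in points of $U$. Exactly $\deg Z_i$ of these points lie on $Z_i$. Lift its equations to linear forms $l_1,\dots,l_n$ over $R$, and put $\Gamma=\mathcal X\cap\{l_1=\dots=l_n=0\}$.

The scheme $\Gamma$ is proper over $R$. Along its closed fibre it lies in $U$ and is étale over $R$. It is therefore contained in $U$ and finite étale over $R$. So $\Gamma$ is a disjoint union of sections $s_1,\dots,s_D$.

The section $(\mu^*l_1,\dots,\mu^*l_n)$ of $\mathcal M^{\oplus n}|_Y$ vanishes transversally, exactly at the $K$-points $\varphi(s_j)_K$. Hence
$$c_1(\mathcal M)^n\cap[Y]=\sum_j[\varphi(s_j)_K].$$
Apply the specialization homomorphism $\mathrm{CH}_*(Y)\to\mathrm{CH}_*(Y_0)$ of [Ful, §20.3]. It commutes with $c_1(\mathcal M)$, sends $[Y]$ to $[Y_0]$, and sends a $K$-point to its reduction. The reduction of $\varphi(s_j)_K$ is the image under $\varphi$ of the closed point of $s_j$. Its class is $[q_i]$ when that point lies on $Z_i$. ∎

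Generic reducedness cannot be dropped: every hypersurface degenerates to a multiple hyperplane.

## 3. Zero-cycles on very general hypersurfaces

The next proposition belongs to a line of work begun by Voisin [V1]; see also [CLS]. For $d\ge 2n+3$ it is essentially contained in the work of Huang, Kadets and Martin [HKM]. We need the boundary case as well, so we give a direct proof. The idea of passing to a hypersurface of higher dimension comes from [RY, HKM].

**Proposition 3.1.** *Let $X\subset\mathbb P^{n+1}_{\mathbb C}$ be very general of degree $d\ge 2n+2$, with hyperplane class $h$. Suppose that*
$$a_1[q_1]+\dots+a_r[q_r]=b\,h^n\quad\text{in }\mathrm{CH}_0(X),\tag{1}$$
*with distinct points $q_i$ and positive integers $a_i,b$. Then $r\ge d-2n$.*

We use two standard facts.

* In a smooth projective family, the locus where a relative cycle is rationally equivalent to zero is a countable union of closed subvarieties [V3, §3.1].
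* (Mumford–Roitman; see [V2, Chapter 10].) Let $Y$ be smooth and projective, let $T$ be a smooth variety, and let $Q_i:T\to Y$ be morphisms. If $\sum a_i[Q_i(t)]\in \mathrm{CH}_0(Y)$ is independent of $t$, then $\sum a_iQ_i^*\eta=0$ for every holomorphic form $\eta$ of positive degree on $Y$.

*Proof.* Let $V=\mathbb C[x_0,\dots,x_{n+1}]_d$. Suppose the proposition fails. By the first fact and countability, there are fixed integers $r\le d-2n-1$, $a_i$ and $b$, a smooth variety $T$, a dominant morphism $F:T\to V$, and morphisms $q_i:T\to\mathbb P^{n+1}$ with the following property. For every $t$, the hypersurface $X_t=\{F(t)=0\}$ is smooth, and the $q_i(t)$ are distinct points of $X_t$ satisfying (1).

Replace $T$ by $\mathrm{GL}_{n+2}\times T$, letting the group translate all the data. Then $q_1$ is a submersion. Choose $\tau\in T$ at which $F$ is also a submersion. Put $F_0=F(\tau)$ and $q=q_1(\tau)$, and work in an affine chart containing $q$. Write $\dot F$ and $\dot q$ for the differentials of $F$ and $q_1$ at $\tau$. Differentiating $F(t)(q_1(t))=0$ gives
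$$\dot F(\xi)(q)+d_qF_0(\dot q(\xi))=0\qquad\text{for all }\xi\in T_\tau T.\tag{2}$$

*Step 1: a hypersurface of dimension $2n$.* Let $V_q\subset V$ be the hyperplane of forms vanishing at $q$, and put $E=\dot F(\ker\dot q)$. By (2), $E\subset V_q$. Since $\dot F$ is surjective, $E$ has codimension at most $n+1$ in $V$, hence at most $n$ in $V_q$. We can therefore choose linear forms $\ell_1,\dots,\ell_n$ vanishing at $q$, and forms $G_1,\dots,G_n$ of degree $d-1$, such that
$$V_q=E+\langle \ell_1G_1,\dots,\ell_nG_n\rangle.\tag{3}$$

Introduce variables $y_1,\dots,y_n$, and let $Y\subset\mathbb P^{2n+1}$ be defined by
$$\Phi=F_0(x)+\sum_j y_jG_j(x)+H(x,y),$$
where $H$ is a general form of degree $d$ in the ideal $(y_1,\dots,y_n)^2$. The hypersurface $Y$ is smooth along $y=0$ because $X_\tau$ is smooth. It is smooth elsewhere by Bertini's theorem.

*Step 2: a family of rationally equivalent cycles.* Let $T'$ be the scheme of pairs $(t,\lambda)$, where $t\in T$ and $\lambda$ is an $n$-tuple of linear forms in $x$, such that $F(t)=\Phi(x,\lambda(x))$. Since $\dot F$ is surjective, $T'$ is smooth at $(\tau,0)$, with tangent space
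$$\Big\{(\xi,\lambda):\ \dot F(\xi)=\sum_j\lambda_jG_j\Big\}.$$
Replace $T'$ by a smooth irreducible neighbourhood of this point.

The map $x\mapsto(x,\lambda(x))$ identifies $X_t$ with a linear section of $Y$. Let $Q_i(t,\lambda)\in Y$ be the image of $q_i(t)$. Pushing (1) forward gives
$$\sum a_i[Q_i(t,\lambda)]=b\,c_1(\mathcal O_Y(1))^{2n},$$
which is independent of $(t,\lambda)$.

*Step 3: $Q_1$ is a submersion at $(\tau,0)$.* Its differential is $(\xi,\lambda)\mapsto(\dot q(\xi),\lambda(q))$. The second component takes every value, because $\dot F$ is surjective. So it suffices to reach $(u,0)$ for each $u\in T_qX_\tau$.

Choose $\xi_0$ with $\dot q(\xi_0)=u$. By (2), $\dot F(\xi_0)\in V_q$. By (3),
$$\dot F(\xi_0)=\dot F(\xi_1)+\sum c_j\ell_jG_j$$
for some $\xi_1\in\ker\dot q$ and $c_j\in\mathbb C$. The vector $(\xi_0-\xi_1,(c_j\ell_j)_j)$ is tangent to $T'$ and maps to $(u,0)$.

*Step 4: conclusion.* We have $K_Y=\mathcal O_Y(d-2n-2)$ and $r-1\le d-2n-2$. A product of linear forms therefore gives $\eta\in H^0(Y,K_Y)$ that vanishes at $Q_i(\tau,0)$ for all $i\ge2$ but not for $i=1$. At $(\tau,0)$, Step 3 gives
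$$\sum a_iQ_i^*\eta=a_1Q_1^*\eta\ne0.$$
This contradicts the Mumford–Roitman theorem. ∎

## 4. Proof of Theorem A

### The lower bound

Let $d\ge2n+2$. By the Lefschetz and Noether–Lefschetz theorems, $\operatorname{Pic}X=\mathbb Z\cdot\mathcal O(1)$. Since $H^1(X,\mathcal O_X)=0$, this remains true over every extension field.

Let $\mathcal X/R$ be a model of $X_{\mathbb C((t))}$ with generically reduced special fibre, and let $Z_1,\dots,Z_r$ be the components of that fibre. Choose a projective embedding of $\mathcal X$. Its hyperplane bundle restricts to $\mathcal O_X(m)$ on the generic fibre, for some $m>0$. Apply Theorem 2.1 with $\mathcal Y=X\times\operatorname{Spec}R$ and $\mathcal M=\mathcal O_X(m)$.

If each $Z_i$ is rational or has constant $\varphi_i$, then
$$m^nh^n=\sum_{i=1}^r\deg(Z_i)[q_i]\quad\text{in }\mathrm{CH}_0(X).$$
After collecting equal points, Proposition 3.1 gives $r\ge d-2n$. Toric varieties are rational, so this proves the "only if" direction of (1) and the lower bound in (2).

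If $r<d-2n$, then some $\varphi_i$ is non-constant. By Ein's theorem [Ein], every subvariety of a very general hypersurface of degree at least $2n+2$ in $\mathbb P^{n+1}$ is of general type. Applying this to the closure of the image of $\varphi_i$ proves (3).

### The upper bound

The remaining assertions follow from the next two lemmas. For $d\le 2n+1$, the first is in [IL].

**Lemma 4.1.** *For a general hypersurface $X\subset\mathbb P^{n+1}_{\mathbb C}$ of degree $d$, some line meets $X$ in at most $\max(1,d-2n)$ points.*

*Proof.* Put $m=\min(d,2n+1)$. It suffices to find a line with contact of order exactly $m$ at some point. In affine coordinates $z,y_1,\dots,y_n$, consider
$$f=z^m+\sum_{1\le j\le m/2}y_jz^{2j-2},$$
which has degree at most $d$. Restrict $f$ to the line $y_j=\alpha_j+\beta_jz$ and substitute $z=\gamma+s$. To first order in $(\alpha,\beta,\gamma)$, the result is
$$s^m+m\gamma s^{m-1}+\sum_{1\le j\le m/2}(\alpha_js^{2j-2}+\beta_js^{2j-1}).$$
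Thus the coefficients of $1,s,\dots,s^{m-1}$ vanish at the origin and have independent differentials there. By the implicit function theorem, every nearby polynomial of degree at most $d$ has a line with contact of order exactly $m$. This condition is constructible, so it holds on a dense Zariski open set. ∎

**Lemma 4.2.** *If a line meets a smooth hypersurface $X\subset\mathbb P^{n+1}_{\mathbb C}$ in exactly $r$ points, then $X$ degenerates to a reduced union of at most $r$ toric varieties.*

*Proof.* A general plane containing the line cuts out a smooth curve $C$. Choose coordinates so that the plane is $x_3=\dots=x_{n+1}=0$ and the line is $x_2=0$ in this plane. Write $\operatorname{div}(x_2|_C)=\sum_{i=1}^r a_iq_i$. We may assume $x_0(q_i)\neq0$ for all $i$.

Let $B=\bigoplus_m H^0(C,\mathcal O(m))$ be the homogeneous coordinate ring of $C$. Scaling $x_3,\dots,x_{n+1}$ degenerates $X$ to the cone
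$$X_1=\operatorname{Proj}B[x_3,\dots,x_{n+1}].$$

Next we use a balanced normal cone in the sense of Knutson [Knu]. Let $e$ be a common multiple of the $a_i$. For $f\in B_m$ put $v(f)=\min_i(e/a_i)\operatorname{ord}_{q_i}f$, and define
$$\mathcal R=\bigoplus_{m\ge0,\ j\in\mathbb Z}\{f\in B_m:v(f)\ge j\}\,t^{-j}.$$
If $v(f)\ge j>0$, then $x_2^j$ divides $f^e$ in $B$. So $\mathcal R$ lies between $B[t,x_2t^{-e}]$ and its normalization, and is finitely generated. It is flat over $\mathbb C[t]$, with fibre $B$ over each $t\ne0$.

Let $z_i$ be a local parameter at $q_i$. Define a ring homomorphism $\theta_i:\mathcal R/t\mathcal R\to\mathbb C[s,u]$ as follows. For $f\in B_m$, send the class of $ft^{-j}$ to $c\,s^mu^j$, where $c$ is the coefficient of $z_i^{ja_i/e}$ in $f/x_0^m$. Here $c=0$ if the exponent is not an integer.

By the definition of $v$, the kernels of the $\theta_i$ intersect in zero. Their images are spanned by monomials. Hence
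$$X_0=\operatorname{Proj}\,(\mathcal R/t\mathcal R)[x_3,\dots,x_{n+1}]$$
is a reduced union of at most $r$ toric varieties, and $X_1$ degenerates to it.

Finally, take a common sufficiently divisible Veronese subalgebra of the two families. This places $X$, $X_1$ and $X_0$ in one Hilbert scheme. The point $[X_1]$ lies in the closure of the $\mathrm{PGL}$-orbit of $[X]$, and $[X_0]$ lies in the closure of the orbit of $[X_1]$. Hence $[X_0]$ lies in the orbit closure of $[X]$. It is therefore the limit of $g(t)[X]$ for some $g\in\mathrm{PGL}(\mathbb C((t)))$. ∎

This completes the proof of Theorem A. The obstruction also applies to many other varieties.

**Corollary 4.3.** *Let $W$ be a smooth complex projective variety of dimension $n+1\ge3$ with $H^1(W,\mathcal O_W)=0$, and let $H$ be ample. For $d\gg0$, a very general $X\in|dH|$ has no toric degeneration.*

*Proof.* We have $H^1(X,\mathcal O_X)=0$. Also $\operatorname{Pic}X=\operatorname{Pic}W$, by the Lefschetz theorem or, when $n=2$, by the Noether–Lefschetz theorem [RS]. By Theorem 2.1, a toric degeneration gives $c_1(L|_X)^n=D[q]$ for some $L\in\operatorname{Pic}W$, $D>0$ and $q\in X$. Fakhruddin [Fak] proved that, for $d\gg0$, any two distinct points of $X$ are linearly independent in $\mathrm{CH}_0(X)$. So $q$ is the only point satisfying this equation.

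Choose a countable algebraically closed field $k_0\subset\mathbb C$ over which $W$ and all its line bundles are defined. A very general $X$ is the base change of the generic member $X_E$, where $E=k_0(|dH|)\subset\mathbb C$. By uniqueness, $q$ is fixed by $\operatorname{Aut}(\mathbb C/E)$. So it is an $E$-point.

The universal divisor is a projective bundle over $W_{k_0}$. By the projective bundle formula, every zero-cycle class on $X_E$ is the restriction of a one-cycle class on $W_{k_0}$. Its degree is thus divisible by $d$. This contradicts the existence of an $E$-point. ∎

## 5. Proof of Theorem B

We use a complete intersection curve as in [AKL]. Their criterion requires a section that vanishes at a single point of the curve. Over a valued field it is enough that all zeros lie in a small disc, and this can always be arranged. The Jacobian argument in Step 2 is familiar from the work of Rumely and Moret-Bailly on integral points [MB].

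Let $n=\dim X\ge1$ and $\delta=\deg X$. Let $P$ be a smooth $K$-point, and let $\varepsilon_1,\dots,\varepsilon_n$ be the standard basis of $\mathbb Z^n$.

### Step 1. A curve and a valuation

Choose general quadrics $f_1,\dots,f_{n-1}$ through $P$. The quadrics through $P$ define an immersion away from $P$, and their differentials span the cotangent space at $P$. By Bertini's theorems,
$$C=X\cap\{f_1=\dots=f_{n-1}=0\}$$
is a geometrically irreducible curve of degree $e=2^{n-1}\delta$, smooth at $P$. In case (a), the non-smooth locus of $X$ has codimension at least two, so $C$ is smooth. In case (b), replace $C$ by $C_{\rm red}$, which has the same degree.

Choose linear forms $x_0,x_1$ with $x_0(P)\ne0$ such that
$$z_i=f_i/x_0^2\quad(i<n),\qquad z_n=x_1/x_0$$
are local coordinates centred at $P$. For $a\in A_m$, let $\hat a=\sum c_\alpha z^\alpha$ be the power series expansion of $a/x_0^m$.

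There is a $\rho>0$ such that $\operatorname{val}c_\alpha+\rho|\alpha|\to\infty$ for all these series. In case (b) this is automatic. In case (a) it follows from the analytic inverse function theorem, which identifies the polydisc $\operatorname{val}z_i\ge\rho$ with a neighbourhood of $P$ for large $\rho$.

For $\omega\in(\rho,\infty)^n$, define the valuation
$$v_\omega\Big(\sum c_\alpha z^\alpha\Big)=\min_\alpha(\operatorname{val}c_\alpha+\omega\cdot\alpha),$$
and write $v_\omega(a)=v_\omega(\hat a)$. We will choose $\omega$ so that $1,\omega_1,\dots,\omega_n$ are linearly independent over $\mathbb Q$. Then for $a\neq0$ the minimum is attained at a unique exponent $\nu(a)$, and $\nu(ab)=\nu(a)+\nu(b)$.

### Step 2. An extremal section

*Claim. There are such an $\omega$, an integer $M>0$, and $f\in A_M$ with $\nu(f)=Me\,\varepsilon_n$.*

Fix an irrational number $\omega_n>\rho$. We first construct a section of some $\mathcal O_C(M)$.

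In case (b), $\operatorname{Pic}^0(C)$ is the group of $\overline{\mathbb F}_p$-points of an algebraic group, so it is torsion. Hence some $\mathcal O_C(M)$ has a section with divisor $Me\,P$.

In case (a), let $D\subset C(K)$ be the open disc $\operatorname{val}z_n>\omega_n$ around $P$. Let $g$ be the genus of $C$, and let $\mathcal J$ be the Néron model of its Jacobian over the valuation ring $\mathcal O_K$.

Each group $\mathcal J(\mathcal O_K/\pi^j)$ is torsion, because it is an iterated extension of the torsion group $\mathcal J(k)$ by $k$-vector spaces. The kernels of reduction modulo $\pi^j$ form a neighbourhood basis of $0$ in $\mathcal J(K)=\mathcal J(\mathcal O_K)$. Thus every element of $\mathcal J(K)$ has a positive multiple in any given neighbourhood of $0$.

Choose $c\ge1$ with $b=ce>2g-2$. Choose distinct points $P_1,\dots,P_b\in D$, and put $E_0=\sum P_i$. The map
$$C^b\to \mathcal J_K,\qquad (Q_i)\mapsto\Big[\sum Q_i-E_0\Big]$$
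is smooth at $(P_i)$, because no nonzero regular differential vanishes on $E_0$. So the image of $D^b$ is a neighbourhood of $0$. For some $l\ge1$ we therefore have
$$l\,[\mathcal O_C(c)(-E_0)]=[E-E_0],$$
where $E$ is a sum of points of $D$. Then $\mathcal O_C(lc)\cong\mathcal O_C(E+(l-1)E_0)$. With $M=lc$, this gives a section all of whose $Me$ zeros lie in $D$.

In both cases, after replacing the section by a power, it lifts to some $f\in A_M$. In the series $\hat f(0,\dots,0,z_n)$, the term of least value has degree $Me$. In case (b) this is the order of vanishing. In case (a), by the theory of Newton polygons, the degree of that term is the number of zeros with $\operatorname{val}z_n>\omega_n$.

Now take $\omega_1,\dots,\omega_{n-1}$ large, subject to linear independence. Every term of $\hat f$ involving $z_i$, with $i<n$, has value at least $v_{(\rho,\dots,\rho)}(\hat f)+\omega_i-\rho$. These terms then do not attain the minimum, and the claim follows.

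### Step 3. The value semigroup

Put $S_m=\nu(A_m\setminus0)$ and $S=\{(m,\alpha):\alpha\in S_m\}$. Choose any elements $a_\alpha\in A_m$ with $\nu(a_\alpha)=\alpha$, one for each $\alpha\in S_m$. Their values are distinct modulo $\mathbb Z$, so
$$v_\omega\Big(\sum c_\alpha a_\alpha\Big)=\min_\alpha\big(\operatorname{val}c_\alpha+v_\omega(a_\alpha)\big).\tag{4}$$
In particular they are linearly independent, and $S_m$ is finite.

They also span $A_m$. Given $a\in A_m$, repeatedly cancel its leading term by a multiple of some $a_\alpha$. The values strictly increase within finitely many cosets of $\mathbb Z$. So the process stops or, by completeness of $K$, converges. Hence
$$\#S_m=\dim A_m\sim\delta m^n/n!.\tag{5}$$

We show that $S$ is finitely generated. The elements $x_0,f_1,\dots,f_{n-1},f$ give the points
$$(1,0),\quad(2,\varepsilon_1),\ \dots,\ (2,\varepsilon_{n-1}),\quad(M,Me\,\varepsilon_n)$$
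of $S$. They span a simplicial cone $\Sigma$ whose slice at $m=1$ has volume $e/(2^{n-1}n!)=\delta/n!$. Together with the point $(1,\varepsilon_n)$ given by $x_1$, they generate the group $\mathbb Z^{n+1}$.

If $S'\subset S$ is a finitely generated submonoid that generates $\mathbb Z^{n+1}$, then $\#S'_m/m^n$ tends to the volume of the slice of its cone at $m=1$ [LM, Proposition 2.1]. A point of $S$ outside $\Sigma$ would give such an $S'$ with volume greater than $\delta/n!$, contradicting (5). Thus $S\subset\Sigma$.

The algebra $k[\Sigma\cap\mathbb Z^{n+1}]$ is a finite module over the subalgebra generated by the $n+1$ displayed points. So is its submodule $k[S]$. Therefore $S$ is finitely generated.

### Step 4. The initial ideal

For sufficiently divisible $m$, every element of $S_{jm}$ is a sum of $j$ elements of $S_m=\{\alpha_0,\dots,\alpha_s\}$. Put $w_i=\omega\cdot\alpha_i$, and choose $a_i\in A_m$ with
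$$v_\omega(\hat a_i-z^{\alpha_i})>w_i.\tag{6}$$
By Step 3, the $a_i$ form a basis of $A_m$. Let $J\subset K[y_0,\dots,y_s]$ be their ideal of relations. Let $I_S\subset k[y]$ be the toric ideal of the points $(1,\alpha_i)$. We claim that $\operatorname{in}_w(J)=I_S$.

Write $\alpha(\beta)=\sum\beta_i\alpha_i$. The monomial $a^\beta$ has value $w\cdot\beta$, and its expansion is $z^{\alpha(\beta)}$ plus terms of greater value.

Let $g=\sum c_\beta y^\beta\in J$ be homogeneous. By linear independence, all terms minimizing $\operatorname{val}c_\beta+w\cdot\beta$ have the same $\operatorname{val}c_\beta$ and the same $\alpha(\beta)$. Since $g(a)=0$, the coefficients of $\operatorname{in}_w(g)$ sum to zero. Hence $\operatorname{in}_w(g)\in I_S$.

Conversely, $I_S$ is generated by the binomials $y^\beta-y^\gamma$ with $|\beta|=|\gamma|$ and $\alpha(\beta)=\alpha(\gamma)$. For such a binomial, of degree $j$ say, $v_\omega(a^\beta-a^\gamma)>w\cdot\beta$. Choose one monomial of degree $j$ in the $a_i$ for each element of $S_{jm}$. These form a basis of $A_{jm}$ by Step 3. Expand $a^\beta-a^\gamma$ in this basis. By (4), every summand has value greater than $w\cdot\beta$. This gives an element of $J$ with initial form $y^\beta-y^\gamma$, and proves the claim.

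### Step 5. The model

Choose a rational vector $\omega'$ so close to $\omega$ that (6) still holds, with $\omega'\cdot\alpha_i$ in place of $w_i$. This is possible because $\omega_i>\rho$, so only finitely many terms of each series matter.

In case (b), first extend scalars to $k((\pi))$. In both cases, adjoin a root of $\pi$ so that all $\pi^{\omega'_i}$ are defined. Call the resulting field $K'$ and its valuation ring $R'$.

Substitute $z_i=\pi^{\omega'_i}u_i$, and put $b_i=\pi^{-\omega'\cdot\alpha_i}a_i$. Then $\hat b_i\in R'[[u]]$, and its reduction is $u^{\alpha_i}$. Let
$$\mathcal A=R'[b_0,\dots,b_s]\subset A\otimes K',$$
graded by $\deg b_i=1$. Choose one monomial of degree $j$ in the $b_i$ for each element of $S_{jm}$. These monomials form a $K'$-basis of $A_{jm}\otimes K'$, and their expansions have linearly independent reductions. Every element of $\mathcal A_j$ has an integral expansion, so they form an $R'$-basis of $\mathcal A_j$.

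It follows that $\mathcal A\otimes_{R'}k\cong k[y]/I_S$. Hence $\operatorname{Proj}\mathcal A$ is a toric model. ∎

**Remark 5.1.** Take $K=\mathbb Q_p$, and let $I\subset\mathbb Z[[t]][y]$ be the preimage of $J$ under $t\mapsto p$. The initial ideals of $J$ are obtained from those of $I$ by setting $t=1$ and reducing modulo $p$ [MR2]. So the Gröbner fan of $I$ constructed in [MR1] has a cone that yields a toric ideal. Condition (6) is $p$-adically open. Hence, if $X$ is defined over $\mathbb Q$, the basis $a_i$ and the ideal $J$ can also be chosen over $\mathbb Q$.

## 6. Proof of Theorem C

Every variety acquires a smooth rational point over a finite extension. So both "if" statements follow from Theorem B. From now on, suppose that $k$ is not algebraic over a finite field.

**Lemma 6.1.** *There are a smooth projective curve $C$ of genus two over $\bar k$ and a line bundle $L$ of degree one on $C$ such that $L(-q)$ is non-torsion for every $q\in C(\bar k)$.*

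*Proof.* Embed $C$ in its Jacobian $\operatorname{Jac}C$ using a base point. We need a point $\xi\in\operatorname{Jac}C(\bar k)$ that lies on no translate of $C$ by a torsion point.

In characteristic $p$, take $C$ and its base point over $\overline{\mathbb F}_p$. Choose an irreducible curve $\Gamma\subset\operatorname{Jac}C$ over $\overline{\mathbb F}_p$ that is not a translate of $C$. Its function field embeds in $\bar k$, so its generic point gives a point $\xi$. Every torsion translate of $C$ is defined over $\overline{\mathbb F}_p$, and so does not contain $\xi$.

In characteristic zero, take any $C$ of genus two and a non-torsion point $\eta\in\operatorname{Jac}C(\bar k)$, which exists by [FJ]. Let $G$ be the group of points having a positive multiple in $\mathbb Z\eta$. The Mordell–Lang theorem (see [McQ]) says that a curve of genus at least two meets a finite-rank subgroup of its Jacobian in a finite set. So $C\cap G$ is finite. Since $G/G_{\rm tors}\cong\mathbb Q$ is infinite, a suitable $\xi\in G$ exists. ∎

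Put $M=L^{\otimes5}$. After a finite extension of $K$, we may assume that $C$ and $M$ are defined over its residue field. Smooth projective curves, and line bundles on them, lift to complete discrete valuation rings. Choose a lift $(\mathcal C,\mathcal N)$ of $(C,M)$. If $K=k((t))$ with $k$ algebraically closed, choose the constant lift.

Since $\deg\mathcal N=5=2g+1$, the bundle $\mathcal N$ gives a projectively normal embedding of $\mathcal C_K$. Let $X$ be the projective cone over this curve. It is a geometrically normal surface.

Over $\bar K$, the class group of $X$ is $\operatorname{Pic}\mathcal C_{\bar K}$, and the local class group at the vertex is $\operatorname{Pic}\mathcal C_{\bar K}/\mathbb Z\mathcal N$. Hence $\operatorname{Pic}X_{\bar K}=\mathbb Z\cdot\mathcal O(1)$.

Let $\mathcal Y=\mathbb P_{\mathcal C}(\mathcal O\oplus\mathcal N)$, with tautological quotient bundle $\mathcal H$. The generic fibre of $\mathcal Y$ is the blow-up of the vertex of $X$, and $\mathcal H$ restricts there to the pullback of $\mathcal O_X(1)$.

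Suppose that $X$ has a toric model. Embed the model in projective space. Its hyperplane bundle is generically $\mathcal O_X(m)$ for some $m>0$. Extend the base to a complete discrete valuation ring with residue field $\bar k$, and apply Theorem 2.1 with $\mathcal M=\mathcal H^{\otimes m}$. We obtain
$$m^2c_1(\mathcal H)^2\cap[Y_0]=5m^2[y]$$
for some point $y\in Y_0$.

Push this equation forward to $C$, and let $q$ be the image of $y$. The class $c_1(\mathcal H)^2$ maps to $c_1(M)$. Hence $L(-q)^{\otimes5m^2}$ is trivial, contradicting Lemma 6.1.

So $X$ has no toric model, which proves (1). The constant lift proves (2). ∎
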